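\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand\dd{{\mathrm d}}
\newcommand\db{\bar\partial}
\newcommand\w{\wedge}
\newcommand\ii{\sqrt{-1}}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\sm{\sigma}
\newcommand\dt{\delta}
\newcommand\vep{\varepsilon}
\newcommand\ta{\theta}
\newcommand\Gm{\Gamma}
\newcommand\td{\tilde}
\newcommand\BC{\mathbb{C}}
\newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
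\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Area Minimization of Minimal Lagrangians]{Hamiltonian Area Minimization\\of Minimal Lagrangians\\in K\"ahler--Einstein Surfaces of Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimal Lagrangians in K\"ahler--Einstein manifolds of negative scalar curvature are known to be stable, both linearly and under the mean curvature flow. We prove a global statement in complex dimension two: every closed embedded minimal Lagrangian in a compact K\"ahler--Einstein surface of negative scalar curvature is the unique area minimizer in its Hamiltonian isotopy class. Moreover, the excess area of a competitor controls its $L^2$-distance to the minimal Lagrangian. No closeness, symmetry or topological assumption is made.

The proof shows that pluricanonical forms act as calibrations for Hamiltonian isotopies. It uses Floer homology with almost special Lagrangian surfaces, which are produced by Donaldson's method in a cyclic cover.
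\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability of Minimal Lagrangians}

Let $L$ be a closed minimal Lagrangian in a K\"ahler--Einstein manifold $(M,g,J,\om)$ with $\Ric_g=\kappa g$. Oh \cite{Oh90,Oh93} computed the second variation of volume along Hamiltonian deformations, and found that $L$ is always stable when $\kappa\leq0$. Lee and Tsai recently showed that this stability is also dynamical.

\begin{thm}[{\cite[Theorem 1.2]{LeeTsai}}]\label{thm_LT}
Suppose that $\kappa\leq0$ and that $L$ is oriented, and fix a Weinstein neighborhood of $L$. If $u:L\to\BR$ is sufficiently small in $C^2$, the mean curvature flow of the graph of $\dd u$ exists for all time and converges smoothly to $L$.
\end{thm}

Both results are local. The corresponding global question, which goes back to Oh, is whether
\begin{align}\label{question}
\operatorname{Vol}(\psi(L))\geq\operatorname{Vol}(L)\quad\text{for every Hamiltonian diffeomorphism }\psi ~.
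\end{align}
In a Calabi--Yau manifold this follows from the calibration argument of Harvey and Lawson \cite{HL82}. When $\kappa>0$, it is known in particular cases: for $\mathbb{RP}^n\subset\mathbb{CP}^n$ by Kleiner and Oh \cite{Oh90}, and for the product of equators in $S^2\times S^2$ by Iriyeh, Ono and Sakai \cite{IOS03}. A proof for the Clifford torus in $\mathbb{CP}^2$ appears in a recent preprint of Luo, Ma and Yin \cite{LMY}.

\subsection{Negative K\"ahler--Einstein Constant}

When $\kappa<0$, the model for \eqref{question} is the fact that a closed geodesic on a hyperbolic surface is the shortest loop in its homotopy class. Y.-I.~Lee \cite{Lee94} extended this to certain Lagrangians in products of two Riemann surfaces. Goldstein \cite{Goldstein} proposed the general problem. He showed that an embedded minimal Lagrangian is calibrated in a tubular neighborhood. For real loci, and for metrics approximating the given one, he used pluricanonical forms to prove minimization under homotopies that avoid a divisor. He also found a null-homotopic immersed minimal Lagrangian sphere, and expressed the hope that global minimization holds in the embedded case. In a related direction, Joyce \cite[section 4.2]{Joyce15} expects minimal Lagrangians to be unique in their Floer-theoretic isomorphism classes when $\kappa<0$. Local uniqueness is due to Lotay and Pacini \cite{LP19}.

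The usual methods do not settle \eqref{question}. A global calibration need not exist: as Lowe, Marques and Neves \cite{LMN} point out, a homology class may contain an embedded minimal Lagrangian although its area minimizer is not Lagrangian. The Lagrangian mean curvature flow can become singular \cite{Neves13}, and so can area minimizers among Lagrangians \cite{SW01}. Finally, $M$ has no Killing fields with which to do integral geometry.

\subsection{Global Minimality of Minimal Lagrangian Surfaces}

Our main result answers the question in complex dimension two.

\begin{thm}[Theorem \ref{thm_main}]\label{thm_intro}
Let $(M,g,J,\om)$ be a compact K\"ahler--Einstein surface of negative scalar curvature, and let $L\subset M$ be a closed, embedded, minimal Lagrangian. There exists $c>0$ such that every Lagrangian $\Gm$ Hamiltonian isotopic to $L$ satisfies
\begin{align*}
\Area(\Gm)\geq\Area(L)+c\int_\Gm\dist(\,\cdot\,,L)^2\,\dd A ~.
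\end{align*}
In particular, $L$ is the unique area minimizer in its Hamiltonian isotopy class.
\end{thm}

The surface $L$ may be non-orientable or disconnected, and nothing is assumed about its homology class.

The proof starts, as in \cite{Goldstein}, with a section $s$ of $K_M^k$ that peaks along $L$. Its $k$-th root is a holomorphic $2$-form $\Om$ on a cyclic cover $Y$ of $M\setminus\{s=0\}$. An isotopy that crosses $\{s=0\}$ does not lift to $Y$, so Stokes' theorem is not available. We prove nevertheless that the preimages of $\Gm$ and $L$ in $Y$ satisfy
\begin{align}\label{key_intro}
\int_{\td\Gm}|\re\Om|\geq\int_{\td L}|\re\Om| ~.
\end{align}
To do so, we use Donaldson's asymptotically holomorphic sections \cite{Donaldson96} to build a closed, almost special Lagrangian surface $S\subset Y$ whose class is approximately dual to a large multiple of $\re\Om$. It is tailored to $\Gm$, so that its number of intersections with $\Gm$ is bounded by the corresponding multiple of the left hand side of \eqref{key_intro}, up to a small error. A holomorphic curve loses index each time it crosses $\{s=0\}$. This is where the sign of the curvature enters. It implies that the Floer homology of $L$ with the image of $S$ is defined, and that its rank is bounded below in terms of the right hand side.

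Bounding volume by Floer-theoretic intersection counts is the idea of Kleiner and Oh, and bounding the index by the Lagrangian angle is the idea of Thomas and Yau \cite{TY02}. The new point is the construction of test surfaces for which these bounds are sharp.

A mean curvature flow starting in the Hamiltonian isotopy class of $L$ has exact mean curvature form \cite{Oh94,Smoczyk96}. Thus it stays in this class for as long as it is embedded, and Theorem \ref{thm_intro} has the following consequence.

\begin{cor}\label{cor_flow}
In the setting of Theorem \ref{thm_intro}, let $\{\Gm_t\}_{0\leq t<T}$ be a smooth, embedded mean curvature flow with $\Gm_0$ Hamiltonian isotopic to $L$. Then, for all $t<T$,
\begin{align*}
c\int_{\Gm_t}\dist(\,\cdot\,,L)^2\,\dd A+\int_0^t\!\int_{\Gm_{t'}}|H|^2\,\dd A\,\dd t'\leq\Area(\Gm_0)-\Area(L) ~.
\end{align*}
\end{cor}

Unlike Theorem \ref{thm_LT}, this does not give long time existence. On the other hand, it holds on the whole Hamiltonian isotopy class, with a constant independent of the initial surface.

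\section{Preliminaries}

Throughout, $M$ is a compact, connected K\"ahler--Einstein surface with $\kappa<0$. Thus $K_M$ is ample, and $[\om]$ is a positive multiple of $c_1(K_M)$.

\subsection{Pluricanonical forms and the Lagrangian angle}

Normalize the metric on $K_M$ so that $\dd z^1\w\dd z^2$ has length one in a unitary coframe. The restriction of $\Om\in K_M$ to an oriented Lagrangian plane is then $|\Om|e^{\ii\ta}\dd A$, and $\ta$ is called the \emph{angle} of the plane. On a Lagrangian $L$, let $\Om_L$ be the unit section of $K_M|_L$ for which $TL$ has angle zero. If $L$ is not oriented, it is defined up to sign. It is parallel exactly when $L$ is minimal \cite{HL82,Oh94}.

\begin{const}\label{const_cover}
Let $k$ be a positive multiple of $4$, and let $s\in H^0(M,K_M^k)$ vanish transversely along a curve $D$. By adjunction, $D$ has genus at least two. Let
\begin{align*}
Y=\{v\in K_M : v^{k}=s\neq0\} ~,\qquad \pi:Y\to M\setminus D ~.
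\end{align*}
This is a $k$-fold cyclic covering. It is connected, since the monodromy around $D$ is transitive. The tautological $2$-form on $K_M$ restricts to a nowhere vanishing holomorphic $2$-form $\Om$ on $Y$, with $|\Om|=|s|^{1/k}$. Angles on $Y$ always refer to $\Om$. We write $\om$ for $\pi^*\om$; it is exact because $\pi^*K_M$ is trivial. For $\Gm\subset M$, write $\td\Gm=\pi^{-1}(\Gm\setminus D)$.
\end{const}

\begin{defn}\label{def_adapted}
Such a section $s$ is \emph{adapted} to a Lagrangian $L$ if it has no zero on $L$ and $|\arg(-s/\Om_L^k)|\leq\frac12$ on $L$.
\end{defn}

In this case the angle of $\td L$ is everywhere within $\frac1{2k}$ of an odd multiple of $\frac\pi k$. Since $4$ divides $k$,
\begin{align}\label{angle_L}
\dist\left(\ta,\tfrac\pi2+\pi\BZ\right)\geq\tfrac\pi k-\tfrac1{2k}\quad\text{on }\td L ~.
\end{align}
In particular $\re\Om$ does not vanish on $\td L$, and we use it to orient $\td L$.

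The following peak sections are of the kind used in \cite{AGM01,Goldstein}.

\begin{lem}\label{lem_peak}
Let $L$ be a closed, embedded, minimal Lagrangian, and let $\rho=\dist(\,\cdot\,,L)$. There exists $c>0$ such that for every large multiple $k$ of $4$, some $s_k\in H^0(M,K_M^k)$ is adapted to $L$ and satisfies
\begin{align*}
|s_k|\geq\tfrac12\ \text{ on }L ~,\qquad |s_k|\leq2e^{-ck\rho^2}\ \text{ on }M ~.
\end{align*}
\end{lem}
\begin{proof}
The metric and $L$ are real analytic, so $\Om_L^2$ extends to a holomorphic section $\tau$ of $K_M^2$ near $L$. Since $\Om_L^2$ is parallel and $\tau$ is holomorphic, $\nabla\tau=0$ at points of $L$. Hence $\log|\tau|$ vanishes to first order along $L$. Its complex Hessian is negative definite, so its real Hessian is negative definite on $J(TL)$. Therefore $|\tau|^{1/2}\leq e^{-c_0\rho^2}$ near $L$, for some $c_0>0$.

Let $\chi$ be a cut-off function supported in this neighborhood and equal to $1$ near $L$. Then $\db(\chi\tau^{k/2})=O(e^{-c_1k})$ for some $c_1>0$. By H\"ormander's $L^2$ estimate and interior estimates on balls of radius $k^{-1/2}$, there is a holomorphic section within $O(ke^{-c_1k})$ of $-\chi\tau^{k/2}$ in the sup norm. By Bertini's theorem, it can be taken transverse to zero. Choose $c\leq c_0$ with $c\max\rho^2<c_1$.
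\end{proof}

\subsection{Asymptotically holomorphic sections}\label{sec_AH}

Let $(W,\sm)$ be a symplectic $4$-manifold, not necessarily compact, with a compatible almost complex structure $I$. Let $E_N$ be the powers of a Hermitian line bundle with connection, indexed so that $E_N$ has curvature $-\ii N\sm$. Norms and distances are measured by
\begin{align*}
g_N=N\sm(\,\cdot\,,I\,\cdot\,) ~.
\end{align*}
A sequence of sections $f_N$ of $E_N$ is \emph{asymptotically holomorphic} if $|\nabla^jf_N|\leq C_j$ and $|\nabla^j\db f_N|\leq C_jN^{-1/2}$ for all $j\geq0$. A section $f$ is \emph{$\eta$-transverse} if $\nabla f$ has a right inverse of norm at most $1/\eta$ wherever $|f|<\eta$.

\begin{thm}[Donaldson \cite{Donaldson96}; see also {\cite[Theorem 2]{Auroux97}}]\label{thm_Don}
Let $f_N$ be asymptotically holomorphic, let $O$ be a neighborhood of a compact set $A\subset W$, and let $\vep>0$. There exist $\eta>0$ and an asymptotically holomorphic sequence $f_N'$, supported in $O$ and of $C^2$-norm at most $\vep$, such that $f_N+f'_N$ is $\eta$-transverse on $A$ for all large $N$.
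\end{thm}

The references state this for closed $W=A$. Their proof adds localized sections with small coefficients, centered at a net of points in the set where transversality is wanted, and so it gives the statement above.

Let $E\to\BC^2$ be the line bundle of curvature $-\ii\sm_0$, where $\sm_0$ is the standard K\"ahler form. Consider a ball of radius at most $(\log N)^2$ whose center lies in a fixed compact subset of $W$. In normal coordinates and radial gauge, $(g_N,I,E_N)$ differs from $(\BC^2,E)$ by $o(1)$ in every $C^j$. In such coordinates, an asymptotically holomorphic sequence subconverges to a bounded holomorphic section of $E$. We call this a \emph{flat limit}.

For a bounded measurable section $e$ of $E_N$, supported in a fixed compact set, let
\begin{align}\label{TN}
(T_Ne)(x)=\frac1{4\pi^2}\int_W\chi(x,y)\,\exp\left(-\tfrac14\dist(x,y)^2\right)\mathcal P_{xy}\,e(y)\,\dd V(y) ~.
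\end{align}
Here $\chi$ is a cut-off near the diagonal that is independent of $N$, and $\mathcal P_{xy}$ is parallel transport along the short geodesic. The kernel is Donaldson's localized section: it has Gaussian decay, and its $\db$ carries an additional factor $N^{-1/2}$. Hence $T_Ne_N$ is asymptotically holomorphic whenever $e_N$ is uniformly bounded. In the flat model, \eqref{TN} is the Bergman projection, which fixes bounded holomorphic sections. Taking flat limits gives the following property.
\begin{itemize}
\item[($*$)] Suppose that, on balls $B(x_N,R_N)$ with $R_N\to\infty$, the sections $e_N$ have uniformly bounded derivatives and $\db e_N\to0$. Then $T_Ne_N-e_N\to0$ at $x_N$, together with its derivatives.
\end{itemize}

\subsection{Holomorphic sections on $\BC^2$}

A bounded holomorphic section $f$ of $E$ has bounded covariant derivatives. If it is $\eta$-transverse, its zero set $Z$ has bounded geometry and a tubular neighborhood of uniform radius. By following the direction in which $|f|$ decreases fastest, one also finds that
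\begin{align}\label{f_lower}
|f|\geq\eta\min\{1,\dist(\,\cdot\,,Z)\} ~.
\end{align}
The same remarks apply to $\eta$-transverse asymptotically holomorphic sequences.

\begin{lem}\label{lem_flat_conn}
The zero set $Z$ of a bounded, $\eta$-transverse, holomorphic section $f$ of $E\to\BC^2$ is non-empty and connected.
\end{lem}
\begin{proof}
If $Z$ were empty, $\log|f|$ would be bounded by \eqref{f_lower}. This is impossible, because its Laplacian would be a negative constant.

Suppose that $Z=Z_0\sqcup Z_1$ with both parts closed and non-empty. Choose a function $G$, bounded with all its derivatives, that equals $j$ on a uniform neighborhood of $Z_j$. Then $\gamma=\db G/f$ is a $\db$-closed $(0,1)$-form with values in $E^{-1}$, bounded with all its derivatives.

On $(0,1)$-forms over $\BC^2$, the curvature terms in the Bochner--Kodaira formula cancel, so the $\db$-Laplacian is $\Box=\frac12\nabla^*\nabla$. By Mehler's formula, the kernel of $e^{-t\nabla^*\nabla}$ has norm
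\begin{align*}
(4\pi\sinh t)^{-2}\exp\left(-\tfrac14|x-y|^2\coth t\right) ~,
\end{align*}
whose integral in $y$ is $(\cosh t)^{-2}$. Hence $\xi=\int_0^\infty e^{-t\Box}\gamma\,\dd t$ is bounded, with $\Box\xi=\gamma$ and $\db\xi=0$. By elliptic estimates, $v=\db^*\xi$ is a bounded solution of $\db v=\gamma$. Now $G-fv$ is a bounded entire function that equals $0$ on $Z_0$ and $1$ on $Z_1$. This contradicts Liouville's theorem.
\end{proof}

The next lemma gives sections that have no superfluous zeros on a prescribed plane.

\begin{lem}\label{lem_model}
There exist $\eta_0,C>0$ with the following property. Let $P\subset\BC^2$ be a real $2$-plane, oriented so that $\sm_0|_P=B\,\dd A$ with $B\geq0$. Then $E$ has a holomorphic section $f_P$ with $|f_P|\leq C$, whose restriction to $P$ is $\eta_0$-transverse and has at most $\frac B{2\pi}\cdot\pi R^2+CR$ zeros in any disc of radius $R\geq1$.
\end{lem}
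\begin{proof}
For a bounded section $e$ of $E|_P$, the section
\begin{align*}
f_P(x)=\int_P\exp\left(-\tfrac14|x-y|^2\right)\mathcal P_{xy}\,e(y)\,\dd A(y)
\end{align*}
is holomorphic on $\BC^2$ and bounded by $4\pi\sup|e|$. If $B=0$, take $e$ to be a parallel unit section. Then $f_P|_P=4\pi e$.

Let $B>0$, and identify $P$ with $\BC$ by its metric and orientation. Let $\vartheta_B$ be the theta section of $E|_P$, obtained from $\vartheta_1$ by dilation. It is holomorphic, its norm is periodic, and its zeros are simple and form a square lattice $\Lambda_B$ of covolume $2\pi/B$. In radial gauge about $x\in P$, it is a holomorphic function times $e^{-B|y-x|^2/4}$. By the mean value property, the choice $e=\vartheta_B$ gives $f_P|_P=\frac{4\pi}{1+B}\vartheta_B$. This is uniformly transverse for $B$ in any interval $[B_0,1]$ with $B_0>0$.

For small $B$, take $e=\vartheta_B/\sqrt{B+|\vartheta_B|^2}$. Let $B\to0$, with arbitrary base points. In radial gauge, every limit of $e$ is a unit constant times either $1$ or a translate of $y/\sqrt{b+|y|^2}$, where $b>0$ is fixed. The corresponding limit of $f_P|_P$ is its convolution with the Gaussian. In the second case this is a translate of $y\,\gamma(|y|)$, where $\gamma>0$ by a reflection argument and $|y|\gamma(|y|)\to4\pi$ at infinity. All these limits are uniformly transverse. So there is $B_0>0$ such that for $B\leq B_0$, the section $f_P|_P$ is uniformly transverse, has exactly one zero within distance $1$ of each point of $\Lambda_B$, and has no other zeros.

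In both cases, the bound on the number of zeros follows by counting lattice points.
\end{proof}

\section{Geometry of the Cyclic Cover}

Fix $s$ as in Construction \ref{const_cover}. Constants may depend on $k$ and $s$ until the proof of Theorem \ref{thm_main}. We would like to apply section \ref{sec_AH} to the symplectic form $\re\Om$ on $Y$. This section modifies that form so that it has a smooth model along $D$.

Let $\mathcal N$ be the normal bundle of $D$. Let $r$ be its fiber norm, and let $\alpha$ be the angular form of its Chern connection. By the symplectic neighborhood theorem, a neighborhood of $D$ in $M$ can be identified with a disc bundle in $\mathcal N$ so that
\begin{align}\label{om_normal}
\om=\om|_D+\dd\left(\tfrac12r^2\alpha\right) ~,
\end{align}
and so that the derivative of the identification is the identity along $D$. Extend $r$ by a constant to the rest of $M$, and pull it back to $Y$.

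\begin{prop}\label{prop_structure}
For every small $\dt>0$, there exist a symplectic form $\sm$ on $Y$ inducing the complex orientation, a compatible almost complex structure $I$, and line bundles $E_N$ as in section \ref{sec_AH}, with the following properties.
\begin{enumerate}
\item $\sm\w\om=0$ and $\om(I\,\cdot\,,I\,\cdot\,)=-\om$. In particular, $I$-complex lines are Lagrangian for $\om$.
\item $|\sm|_g$ is bounded independently of $\dt$, and $|\sm-\re\Om|_g\leq\dt$ where $r\geq2\dt$.
\item The angle of an $I$-complex line satisfies $|\ta|\leq2/k$ everywhere, and $|\ta|\leq\dt$ where $r\geq2\dt$.
\item For some $r_0>0$, there is a $(k+1)$-fold covering $q:\{0<r<r_0\}\to V\setminus D$, where $V\subset T^*D$ is a disc bundle, under which $\om,\sm,I$ and $E_N$ are pulled back from smooth data on $V$. The zero section $D\subset V$ is Lagrangian for $\sm$, and $E_N|_D$ has a parallel unit section. The metric $\sm(\,\cdot\,,I\,\cdot\,)$ is uniformly equivalent to $\pi^*g$ on $Y$.
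\end{enumerate}
\end{prop}
\begin{proof}
\textit{The model near $D$}. The linearization of $s$ along $D$ is a $k$-canonical form on the total space of $\mathcal N$. For a coordinate $z$ on $D$ and a suitable linear fiber coordinate $w$, it is $w(\dd w\w\dd z)^k$. The leading term of $\Om$ is therefore
\begin{align*}
\Om_0=w^{1/k}\dd w\w\dd z=\dd\lambda ~,\qquad\lambda=\tfrac k{k+1}w^{1+1/k}\dd z ~.
\end{align*}
The form $\lambda$ is globally defined, being a multiple of the contraction of $\Om_0$ with the Euler field.

Choose $h(r)>0$ with $-\frac1k\leq rh'/h\leq0$, equal to $1$ for $r\geq\dt$ and to a multiple of $r^{-1/k}$ near $r=0$. Since $\dd\lambda=(1+\frac1k)(\dd r/r+\ii\alpha)\w\lambda$, \eqref{om_normal} gives $\dd(h\lambda)\w\om=0$. Moreover, $h^{-1}\dd(h\lambda)-\Om_0=(h'/h)\,\dd r\w\lambda$. Hence, on every Lagrangian plane,
\begin{align}\label{h_error}
\left|h^{-1}\dd(h\lambda)-\Om_0\right|\leq\tfrac1{k+1}|\Om_0| ~.
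\end{align}

Near $D$, let $q$ send a point to the covector $h\lambda\in T^*D$. This is a $(k+1)$-fold covering away from $D$, and $\dd(h\lambda)$ is the pull-back of the canonical holomorphic $2$-form of $T^*D$. For a suitable Hermitian metric on $T^*D$, the fiber norm pulls back to $r$, and the angular form pulls back to $(1+\frac1k)\alpha$. So $q$ is uniformly locally bi-Lipschitz, and by \eqref{om_normal}, $\om$ is the pull-back of a smooth symplectic form.

\textit{Gluing the model to $\Om$}. The form $\Om-\Om_0$ is closed, satisfies $(\Om-\Om_0)\w\om=0$, and is $O(r^{1+1/k})$. Radial integration gives $\Om-\Om_0=\dd\beta$ with $\beta=O(r^{2+1/k})$. These bounds persist under $r\partial_r$ and under derivatives along the circle bundle. Let $\chi(r)$ increase from $0$ at $r=\dt$ to $1$ at $r=2\dt$. Then
\begin{align*}
\dd(\chi\beta)\w\om=b\,\om^2 ~,
\end{align*}
where $b$ is supported in $\{\dt\leq r\leq2\dt\}$ and $|b|+\dt|\dd b|=O(\dt^{1+1/k})$.

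The generating deck transformation rotates the circle fibers and multiplies $b$ by $e^{2\pi\ii/k}$. So $b$ has mean zero on each circle fiber. If $X$ generates the circle action, we can thus write $b=Xu$, where $u$ has the same support and bounds as $b$. Define
\begin{align*}
\Om'=\dd(h\lambda)+\dd(\chi\beta)-2\,\dd(u\,\iota_X\om) ~.
\end{align*}
It equals $\Om$ for $r\geq2\dt$, and so extends to $Y$. It is closed, $\Om'\w\om=0$, and $|\Om'|$ is bounded independently of $\dt$. On $\{\dt\leq r\leq2\dt\}$, its last two terms are $O(\dt)|\Om|$. With \eqref{h_error}, for small $\dt$,
\begin{align}\label{Om_error}
|h^{-1}\Om'-\Om|\leq\tfrac1k|\Om|\quad\text{on every Lagrangian plane.}
\end{align}
In particular, the orthogonal complement of $\om,\re\Om',\im\Om'$ for the wedge product contains no non-zero decomposable form. The wedge product has signature $(3,3)$ and $\om^2>0$, so these three forms span a positive definite $3$-plane.

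\textit{The line bundle}. Let $\lambda'$ be a real $1$-form on $Y$ that equals $\re(h\lambda)$ near $D$. Then $\re\Om'-\dd\lambda'$ defines a class in $H^2_c(Y;\BR)$. Every class in this space has a compactly supported representative $\tau$ with $\tau\w\om=0$. Indeed, for any representative $\tau_0$ we have $\int_Y\tau_0\w\om=0$, since $\om$ is exact. As $Y$ is connected, $\tau_0\w\om=\dd(\gamma\w\om)$ for a compactly supported $1$-form $\gamma$, and we take $\tau=\tau_0-\dd\gamma$.

We can therefore choose such a $\tau$, arbitrarily small, for which $\sm=\re\Om'+\tau$ makes the class of $\sm-\dd\lambda'$ rational. This gives the bundles $E_N$. Near $D$ they are trivial, with connection $\dd-\ii N\lambda'$.

\textit{The almost complex structure}. Let $\nu$ be the component of $\im\Om'$ orthogonal to $\sm$. The forms $\sm,\om,\nu$ are orthogonal and span the self-dual forms of a conformal structure. Let $I$ be the orthogonal almost complex structure determined by $\sm$. Then $\om$ and $\nu$ are anti-invariant, and so vanish on $I$-complex lines. On these lines $\arg\Om'$ is as small as we wish if $\tau$ is small, and (iii) follows from \eqref{Om_error}. The other properties hold by construction.
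\end{proof}

\section{Almost Special Lagrangian Surfaces}

Fix the data of Proposition \ref{prop_structure}, and closed embedded Lagrangians $L,\Gm\subset M$. The word Lagrangian refers to $\om$ from now on. The purpose of this section is to prove the following.

\begin{prop}\label{prop_test}
For every $\vep>0$ and all large $N$, there exist a closed, embedded, oriented Lagrangian $S\subset Y$ and a Hamiltonian image $\Gm'$ of $\Gm$ with the following properties.
\begin{enumerate}
\item The angle of $S$ satisfies $|\ta|\leq3/k$ everywhere, and $|\ta|\leq2\dt$ where $r\geq2\dt$.
\item $S\cdot\Sigma=\frac N{2\pi}\int_\Sigma\sm$ for every closed oriented surface $\Sigma\subset Y$.
\item The only multiple points of $\pi|_S$ are transverse double points. Both $L$ and $\Gm'$ miss them, and are transverse to $\pi(S)$.
\item $\#(\Gm'\cap\pi(S))\leq\frac N{2\pi}\left(\int_{\td\Gm}|\sm|+\vep\right)$.
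\end{enumerate}
\end{prop}

\subsection{The section}

Integrate the kernel in \eqref{TN} against the parallel unit section over $D\subset V$. This gives an asymptotically holomorphic sequence on $V$ whose norm is bounded below on $D$, as in Auroux, Gayet and Mohsen \cite{AGM01}. By Theorem \ref{thm_Don}, a small perturbation $f^V_N$ of it is $\eta_1$-transverse on $\{r\leq r_0/2\}$, for some $\eta_1>0$, and is still bounded below on $D$.

Let $\dt_1<r_0/2$ be a regular value of $r|_\Gm$, to be chosen later. Choose disjoint $g_N$-balls $B_i\subset\{r>\dt_1\}$, centered on $\td\Gm$ and with radii between $\log N$ and $(\log N)^2$, that cover all but a fraction $o(1)$ of the area of $\td\Gm\cap\{r>\dt_1\}$. Such balls are obtained by packing at a growing number of successively much smaller scales, since each scale covers a definite fraction of what remains. Let $B_i'\subset B_i$ be the concentric ball whose radius is smaller by $\sqrt{\log N}$.

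Define a section $e_N$ as follows. On $B_i$, it is the section $f_{P_i}$ of Lemma \ref{lem_model}, where $P_i$ is the tangent plane of $\td\Gm$ at the center. On $\{\dt_1/8\leq r\leq\dt_1\}$, it is $q^*f_N^V$. Elsewhere it is zero. Let $\chi$ equal $1$ for $r\leq\dt_1/4$ and $0$ for $r\geq\dt_1/2$. The sequence
\begin{align*}
\chi\,q^*f_N^V+(1-\chi)\,T_Ne_N
\end{align*}
is asymptotically holomorphic on $Y$. Apply Theorem \ref{thm_Don} to it, with $A=\{r\geq\dt_1/2\}$ and $O=\{r>\dt_1/4\}$. Take the size $\vep_1$ of the perturbation small in terms of $\eta_0$ and $\eta_1$, independently of $\dt_1$. By ($*$), the resulting sections $f_N$ satisfy the following for large $N$.
\begin{itemize}
\item[(a)] $f_N=q^*f^V_N$ on $\{r\leq\dt_1/4\}$.
\item[(b)] $f_N$ is $2\vep_1$-close to $q^*f_N^V$ in $C^2$ on $\{r\leq\dt_1-N^{-1/4}\}$.
\item[(c)] $f_N$ is $2\vep_1$-close to $f_{P_i}$ in $C^2$ on $B_i'$.
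\item[(d)] $f_N$ is $\eta$-transverse on $Y$, where $\eta>0$ may depend on $\dt_1$ but not on $N$.
\end{itemize}

The zero set $Z$ of $f_N$ stays at a definite $g_N$-distance from $D$. It is thus a closed surface in $Y$, with uniformly bounded geometry and a tubular neighborhood of uniform radius. Its tangent planes are within $O(N^{-1/2})$ of $I$-complex lines. Writing $\om_N=N\om$, we have
\begin{align}\label{om_on_Z}
|\nabla^j(\om_N|_Z)|\leq C_jN^{-1/2} ~.
\end{align}

\subsection{The Lagrangian correction}

To make $Z$ Lagrangian, we need a small primitive of $\om_N|_Z$. The estimate \eqref{om_on_Z} does not suffice, because the diameter of $Z$ is at least of order $N^{1/2}$. The first step is to compare the intrinsic and extrinsic distances on $Z$.

\begin{lem}\label{lem_conn}
There are constants $R_0$ and $C(R)$ such that the following hold for large $N$. Every point of $Y$ is within distance $R_0$ of $Z$. Any two points of $Z$ at distance at most $R$ in $Y$ are joined in $Z$ by a path of length at most $C(R)$.
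\end{lem}
\begin{proof}
For points in a fixed compact subset of $Y$, a sequence of counterexamples would have a flat limit contradicting Lemma \ref{lem_flat_conn}. For the same reason, both statements hold for the zero set of $f_N^V$ near $D\subset V$.

It remains to lift these statements by $q$, using (a). The first one lifts directly. The second one lifts for points whose distance from $D$ exceeds some $R_1(R)$, because the path in $V$ then lies in a ball over which $q$ is a trivial covering.

Now take two points of $Z$ at bounded distance from each other and from $D$. By lifting paths from $V$, join each of them in $Z$, with bounded length, to a point at distance greater than $R_2=R_1(3R_0)+R_0$ from $D$. These two new points are joined in $Y$ by a path of bounded length that goes around $D$ and stays at distance greater than $R_2$ from it. Approximate this path by a chain of boundedly many points of $Z$, with consecutive distances at most $3R_0$, and apply the previous case.
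\end{proof}

\begin{lem}\label{lem_primitive}
There is a $1$-form $\beta$ on $Z$ with $\dd\beta=\om_N|_Z$ and $|\nabla^j\beta|\leq C_jN^{-1/2}$.
\end{lem}
\begin{proof}
Write $\nabla f_N/f_N=\dd\log|f_N|+\ii a$. As currents, $\dd a=2\pi[Z]-N\sm$. Since $\sm\w\om=0$, every Lipschitz function $G$ on $Y$ satisfies
\begin{align*}
2\pi\int_ZG\,\om_N=-\int_Y\dd G\w\om_N\w a ~.
\end{align*}
There is no boundary term at $D$, because all the forms are bounded there and the volume of $\{r=t\}$ tends to zero with $t$.

Asymptotic holomorphicity gives $a=-\dd\log|f_N|\circ I+O(N^{-1/2}/|f_N|)$. Let $\om^I_N=\om_N(I\,\cdot\,,\,\cdot\,)$. The form $\om_N-\ii\om^I_N$ is of type $(2,0)$, so $\om_N\w(\gamma\circ I)=-\om_N^I\w\gamma$ for every $1$-form $\gamma$. Hence
\begin{align*}
\om_N\w a=\om_N^I\w\dd\log|f_N|+O(N^{-1/2}/|f_N|) ~.
\end{align*}
Integrate the first term by parts, and note that $|\dd\om^I_N|=O(N^{-1/2})$ by scaling. The result is
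\begin{align}\label{flux}
\int_ZG\,\om_N=\int_Y\dd G\w\Theta ~,\qquad|\Theta|\leq CN^{-1/2}\left(\bigl|\log|f_N|\bigr|+|f_N|^{-1}\right) ~,
\end{align}
for a $3$-form $\Theta$ independent of $G$. By \eqref{f_lower}, the $L^1$-norm of $\Theta$ on any unit ball is $O(N^{-1/2})$.

Take a maximal $1$-separated set $\{x_i\}$ in $Y$, and a partition of unity $\{\chi_i\}$ subordinate to the balls $B(x_i,2)$. We may assume that the $\chi_i$ are uniformly Lipschitz, and have uniformly bounded derivatives along $Z$. Set
\begin{align*}
m_i=\int_Z\chi_i\,\om_N ~,\qquad m_{ij}=\int_Y(\chi_j\dd\chi_i-\chi_i\dd\chi_j)\w\Theta ~.
\end{align*}
Then $m_{ij}=-m_{ji}=O(N^{-1/2})$, and $m_{ij}=0$ unless $\dist(x_i,x_j)\leq4$. By \eqref{flux}, $m_i=\sum_jm_{ij}$.

Let $\mu_i$ be a bump $2$-form on $Z$ of integral one, with uniformly bounded derivatives, supported within distance $R_0+1$ of $x_i$. Then
\begin{align*}
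\om_N|_Z=\sum_i(\chi_i\,\om_N|_Z-m_i\mu_i)+\sum_{i<j}m_{ij}(\mu_i-\mu_j) ~.
\end{align*}
Each summand has integral zero, and is $O(N^{-1/2})$ with all its derivatives. By Lemma \ref{lem_conn}, it is supported in an \emph{intrinsic} ball of $Z$ of bounded radius. Since $Z$ has bounded geometry, the summand has a primitive of the same size, supported in a slightly larger ball. These balls have bounded overlap, and the sum of the primitives is the required $\beta$.
\end{proof}

Extend $\beta$ to a form $\hat\beta$ with the same bounds, supported in the tubular neighborhood of $Z$. Moser's argument for the path $\om_N-t\,\dd\hat\beta$ gives a compactly supported diffeomorphism $\Phi$ of $Y$ with $\Phi^*\om_N=\om_N-\dd\hat\beta$. It is $O(N^{-1/2})$-close to the identity in every $C^j$.

Thus $S=\Phi(Z)$ is an embedded Lagrangian whose tangent planes are within $o(1)$ of $I$-complex lines. It satisfies Proposition \ref{prop_test} (i) by Proposition \ref{prop_structure} (iii). It satisfies (ii) because it is isotopic to the zero set of a section of $E_N$. By composing $\Phi$ with a generic and arbitrarily small Hamiltonian diffeomorphism of $Y$, we arrange the part of (iii) that does not involve $\Gm'$.

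\subsection{Counting intersections}

\begin{proof}[Proof of Proposition \ref{prop_test}]
It remains to find $\Gm'$. Choose a family $\{\psi_t\}_{t\in\BR^m}$ of Hamiltonian diffeomorphisms of $M$, with $\psi_0$ the identity, such that $t\mapsto\psi_t(x)$ is a submersion at $t=0$ for every $x$. We take $\Gm'=\psi_t(\Gm)$ with $|t|\leq\ell=\vep_2N^{-1/2}$, where $\vep_2$ is small and independent of $\dt_1$. By Sard's theorem, (iii) holds for almost every $t$.

For measurable $U\subset\Gm$, let $n_t(U)$ be the number of $x\in U$ with $\psi_t(x)\in\pi(S)$. Let $\Gm_1$ be the set of points of $\Gm\setminus D$ all of whose $k$ preimages lie in the balls $B_i'$, at $g_N$-distance at least $1$ from their boundaries. Let $\Gm_2=\Gm\cap\{r\leq\dt_1-2N^{-1/4}\}$, and let $\Gm_3$ be the rest of $\Gm$. The $g$-area of $\Gm_3$ tends to zero as $N\to\infty$.

\textit{The set $\Gm_1$}. On $B_i'$, the map $\psi_t$ lifts to a map $\td\psi_t$ that is $(C\vep_2+o(1))$-close to the identity in $C^1$ for $g_N$. Each point counted by $n_t(\Gm_1)$ gives a zero of $f_N\circ\Phi^{-1}\circ\td\psi_t$ on some $\td\Gm\cap B_i'$. By (c), this section is $C^1$-close to $f_{P_i}|_{P_i}$, which is $\eta_0$-transverse. If $\vep_1$ and $\vep_2$ are small, each of its zeros is therefore near a zero of $f_{P_i}|_{P_i}$, and at most one is near each. The radii of the balls tend to infinity, so Lemma \ref{lem_model} gives
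\begin{align}\label{count_good}
n_t(\Gm_1)\leq\frac N{2\pi}\int_{\td\Gm}|\sm|+o(N) ~.
\end{align}

\textit{The sets $\Gm_2$ and $\Gm_3$}. Here areas and distances are measured by $g$. Fix $C$ so that $\psi_t$ moves points by at most $C\ell$. Suppose that $\pi(S)\cap B(x,C\ell)$ has area at most $A\ell^2$ for every $x\in U$. For given $x$ and $y$, the set $\{|t|\leq\ell:\psi_t(x)=y\}$ has $(m-4)$-dimensional measure $O(\ell^{m-4})$. By the coarea formula,
\begin{align}\label{average}
\operatorname*{average}_{|t|\leq\ell}\ n_t(U)\leq C'A\,\ell^{-2}\Area(U)=C'A\,\vep_2^{-2}N\Area(U) ~.
\end{align}
By (d), such a constant $A$ exists on all of $M$, independently of $N$. So the average of $n_t(\Gm_3)$ is $o(N)$. By (a) and (b), on $\Gm_2$ we may take $A$ to be independent of $\dt_1$ as well.

Since $D$ is symplectic and $\Gm$ is Lagrangian, $\Gm\cap D$ has measure zero in $\Gm$. We can thus choose $\dt_1$, before $N$, so that the average of $n_t(\Gm_2)$ is at most $\vep N/4\pi$. Together with \eqref{count_good}, this proves (iv) for a set of $t$ of positive measure.
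\end{proof}

\section{Floer Homology}

In this section, $s$ is adapted to $L$. Take $\dt\leq\frac1{4k}$ so small that $r>2\dt$ on $L$, and let $S$ be given by Proposition \ref{prop_test}. We regard $S$ as an immersed Lagrangian in $M$.

\subsection{The index formula}

For a Lagrangian plane at a point of $M\setminus D$, the angle $\ta$ is defined modulo $2\pi/k$. For transverse Lagrangian planes $P,P'$, there is a unitary basis in which
\begin{align}\label{char_angles}
P=\BR\oplus\BR ~,\qquad P'=e^{\ii\alpha_1}\BR\oplus e^{\ii\alpha_2}\BR ~,\qquad\alpha_1,\alpha_2\in(0,\pi) ~.
\end{align}
Let $\phi(P,P')=\alpha_1+\alpha_2\in(0,2\pi)$. Note that $\phi(P',P)=2\pi-\phi(P,P')$.

Consider a polygon $u$ in $M$ whose sides lie on $L$ or lift to $S$. At its $m$ corners, the tangent plane jumps from $P_i$ to a transverse plane $P_i'$. Let $\phi_i=\phi(P_i,P_i')$, and let $\Delta\ta$ be the total change of $\ta$ along the sides. The Cauchy--Riemann operator of $u$, with fixed domain, has index
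\begin{align}\label{index}
\ind(u)=2+\frac1\pi\Bigl(\Delta\ta+\sum_{i=1}^m(\phi_i-2\pi)\Bigr)-\frac2k\,u\cdot D ~.
\end{align}
Indeed, the index is $2+\mu$, where $\mu$ is the Maslov index of the boundary loop closed up by the clockwise short path at each corner \cite[section 11]{Seidel08}. That path changes $\ta$ by $\phi_i-2\pi$. In a unitary trivialization of $u^*TM$, the section $s$ winds $u\cdot D$ times along the boundary. So the total change of $\ta$ around the loop is $\pi\mu+\frac{2\pi}k\,u\cdot D$, which gives \eqref{index}.

\subsection{Absence of bubbling}

Fix a small tubular neighborhood of $D$ whose closure is disjoint from $L\cup\pi(S)$. Let $\mathcal J$ be the set of $\om$-compatible almost complex structures that equal $J$ on it. A curve that is holomorphic for such a structure, and has boundary on $L\cup\pi(S)$, satisfies $u\cdot D\geq0$. Equality holds only if it misses $D$.

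A \emph{teardrop} is a disc with boundary on $\pi(S)$ and exactly one corner. We use the decomposition theorem of Lazzarini \cite{Lazzarini11}, and its extension to immersions by Perrier \cite{Perrier}. It concerns a non-constant holomorphic polygon of finite area whose boundary lies on a closed Lagrangian with only transverse double points. The relative homology class of such a polygon is a sum, with positive integer coefficients, of classes of simple holomorphic polygons.

\begin{lem}\label{lem_bubble}
For generic $J'\in\mathcal J$, there are no non-constant $J'$-holomorphic spheres, discs with boundary on $L$ or $S$, or teardrops.
\end{lem}
\begin{proof}
No non-constant sphere lies in the neighborhood of $D$, since $D$ is aspherical. Hence, for generic $J'$, all simple spheres and polygons are regular. A non-constant sphere has $c_1\leq-1$. So the moduli space of simple spheres has dimension $2c_1-2\leq-4$, and there are no spheres.

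For a polygon with boundary on $L$ alone, or on $\pi(S)$ alone, let
\begin{align*}
\varkappa(u)=\frac1\pi\Bigl(\Delta\ta+\sum_{i=1}^m(\phi_i-\pi)\Bigr)-\frac2k\,u\cdot D ~.
\end{align*}
The quantity $\phi_i-\pi$ changes sign when a jump is reversed. Thus the expression in parentheses is the value of a degree one cohomology class on $\partial u$, and $\varkappa$ is additive on relative homology classes. By \eqref{index}, the moduli space at a simple polygon has dimension $\ind(u)+m-3=\varkappa(u)-1$. So $\varkappa\geq1$ for simple polygons. By the decomposition theorem, $\varkappa\geq1$ for all non-constant polygons.

The angle is a real-valued function on both $L$ and $S$. A disc without corners therefore has $\Delta\ta=0$ and $\varkappa\leq0$, and must be constant.

A teardrop has $\phi_1<2\pi$ and $|\Delta\ta|\leq6/k<2\pi/k$. If $u\cdot D\geq1$, then $\varkappa(u)<1$, which is impossible. If $u\cdot D=0$, then $u$ misses $D$, and it has a lift to $Y$ with boundary on $S$. The two branches at the corner then pass through the same point of $Y$. This is impossible, since $S$ is embedded.
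\end{proof}

It follows that the Floer homology $HF(L,S)$ is defined by the classical construction \cite{Floer88}, over the Novikov field with coefficients in $\BZ/2$. The complex is generated by $L\cap\pi(S)$. The differential counts strips of index one whose second side lifts continuously to $S$, for a generic path in $\mathcal J$ with both endpoints equal to $J'$.

To see that the moduli spaces are compact up to breaking, suppose that the gradient blows up with bounded energy. Rescaling and removal of singularities (see \cite{IS02} for the immersed case) then produce a sphere, a disc or a teardrop. Discs and teardrops are excluded by Lemma \ref{lem_bubble}. Spheres are absent even in generic three-parameter families, by the dimension count in its proof.

The same argument applies to continuation maps and their homotopies, if one uses $\psi_*J'$ along the boundary on $\psi(L)$. There is no need for $\psi(L)$ to avoid $D$. Hence Floer homology is invariant under Hamiltonian isotopy, and
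\begin{align}\label{Floer_bound}
\#(\psi(L)\cap\pi(S))\geq\dim HF(L,S)
\end{align}
whenever $\psi(L)$ is transverse to $\pi(S)$ and misses its double points.

\subsection{The rank estimate}

\begin{prop}\label{prop_rank}
With $\td L$ oriented by $\re\Om$, we have $\dim HF(L,S)\geq S\cdot\td L$.
\end{prop}
\begin{proof}
The generators correspond to the points $x\in S\cap\td L$. Let $\phi(x)=\phi(T_xS,T_x\td L)$, and let $\ta_S$ be the angle of $S$. Modulo $\pi$, the angle of $\td L$ at $x$ is $\ta_S(x)+\phi(x)$. Since $|\ta_S(x)|\leq2\dt\leq\frac1{2k}$, \eqref{angle_L} gives
\begin{align}\label{phi_gap}
\dist\left(\phi(x),\tfrac\pi2+\pi\BZ\right)\geq\tfrac{\pi-1}k ~.
\end{align}
Call $x$ \emph{low}, \emph{middle} or \emph{high} according as $\phi(x)$ lies in $(0,\frac\pi2)$, $(\frac\pi2,\frac{3\pi}2)$ or $(\frac{3\pi}2,2\pi)$. Let $n_-$, $n_0$ and $n_+$ be the numbers of generators of these three kinds.

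We first compute the intersection signs. Let $(e_1,e_2)$ be a basis as in \eqref{char_angles} that is positive for $S$. The frame $(e_1,e_2,e^{\ii\alpha_1}e_1,e^{\ii\alpha_2}e_2)$ is negative for the complex orientation. On its last two vectors, $\re\Om$ takes the value $|\Om|\cos(\ta_S+\phi)$, which has the sign of $\cos\phi$ by \eqref{phi_gap}. So $x$ is a positive intersection exactly when it is a middle generator, and
\begin{align*}
S\cdot\td L=n_0-n_--n_+ ~.
\end{align*}

Now let $u$ be a strip counted by the differential. Let $x$ be the corner at which its boundary passes from $S$ to $L$, and let $y$ be the other corner. The angle changes by at most $\frac1k$ along each side, so $|\Delta\ta|\leq\frac2k$. By \eqref{index} and $u\cdot D\geq0$,
\begin{align*}
\phi(x)-\phi(y)=\pi-\Delta\ta+\tfrac{2\pi}k\,u\cdot D\geq\pi-\tfrac2k ~.
\end{align*}
If $x$ were not high and $y$ were not low, \eqref{phi_gap} would give $\phi(x)-\phi(y)\leq\pi-\frac{2(\pi-1)}k$, a contradiction. Hence all non-zero entries of the matrix of the differential, indexed by $(x,y)$, lie in $n_+$ rows and $n_-$ columns. Its rank is at most $n_++n_-$, and
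\begin{align*}
\dim HF(L,S)\geq(n_-+n_0+n_+)-2(n_-+n_+)=S\cdot\td L ~. \qquad\qedhere
\end{align*}
\end{proof}

\section{Proof of the Main Theorem}

We first prove \eqref{key_intro}. It does not require $L$ to be minimal.

\begin{thm}\label{thm_calibration}
Let $s\in H^0(M,K_M^k)$ be adapted to a closed embedded Lagrangian $L$. Then every $\Gm$ Hamiltonian isotopic to $L$ satisfies
\begin{align*}
\int_{\td\Gm}|\re\Om|\geq\int_{\td L}|\re\Om| ~.
\end{align*}
\end{thm}
\begin{proof}
For small $\dt$ and $\vep$, take $\sm$ from Proposition \ref{prop_structure}, and $S$ and $\Gm'$ from Proposition \ref{prop_test}. By Proposition \ref{prop_rank} and \eqref{Floer_bound},
\begin{align*}
\frac N{2\pi}\int_{\td L}\sm=S\cdot\td L\leq\dim HF(L,S)\leq\#(\Gm'\cap\pi(S))\leq\frac N{2\pi}\Bigl(\int_{\td\Gm}|\sm|+\vep\Bigr) ~.
\end{align*}
Divide by $N$, let $\vep\to0$, and then let $\dt\to0$. The theorem follows from Proposition \ref{prop_structure} (ii) and dominated convergence.
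\end{proof}

\begin{thm}\label{thm_main}
Let $L$ be a closed, embedded, minimal Lagrangian in a compact K\"ahler--Einstein surface of negative scalar curvature, and let $\rho=\dist(\,\cdot\,,L)$. There exists $c>0$ such that every $\Gm$ Hamiltonian isotopic to $L$ satisfies
\begin{align*}
\Area(\Gm)\geq\Area(L)+c\int_\Gm\rho^2\,\dd A ~.
\end{align*}
If $\Area(\Gm)=\Area(L)$, then $\Gm=L$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm_calibration} to the sections $s_k$ of Lemma \ref{lem_peak}, and denote the constant of that lemma by $c'$. Over a Lagrangian plane of angle $\ta$, the sum of $|\re\Om|$ over the $k$ sheets of $Y$ is
\begin{align*}
|s_k|^{1/k}\sum_{j=1}^k\left|\cos\left(\ta+\tfrac{2\pi j}k\right)\right|\dd A=\left(\tfrac{2k}\pi+O(1)\right)|s_k|^{1/k}\,\dd A ~,
\end{align*}
uniformly in $\ta$. It follows that
\begin{align*}
\left(\tfrac{2k}\pi+O(1)\right)2^{1/k}\int_\Gm e^{-c'\rho^2}\dd A\geq\left(\tfrac{2k}\pi-O(1)\right)2^{-1/k}\Area(L) ~.
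\end{align*}
Dividing by $k$ and letting $k\to\infty$ gives
\begin{align*}
\int_\Gm e^{-c'\rho^2}\dd A\geq\Area(L) ~.
\end{align*}
Since $\rho$ is bounded on $M$, there is $c>0$ with $e^{-c'\rho^2}\leq1-c\rho^2$, and the inequality follows.

If the areas agree, then $\Gm\subset L$. Both are closed surfaces of the same area, so $\Gm=L$.
\end{proof}

\subsection{Higher dimensions}

Our argument does not settle \eqref{question} in complex dimension $n\geq3$. The dimension is used in two essential places. First, $\re\Om$ is a symplectic form only when $n=2$, and this is what lets Donaldson's method produce almost special Lagrangians. Second, the sum of the angles at a double point is in general bounded by $n\pi$. For $n\geq3$, the index formula therefore no longer excludes teardrops that meet $D$. An extension by this method would need another construction of the test Lagrangians, together with a treatment of the obstructions to Floer homology.

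\end{document}
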